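\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb CP}
\newcommand{\gt}{\mathfrak t}
\newcommand{\TC}{T^{\mathbb C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Holomorphic Torus Actions:\\[1ex]
the K\"ahler Condition and the One-Skeleton}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small {\bf Abstract.}
We prove that a compact complex manifold with a holomorphic torus action having a fixed point is K\"ahler if and only if some equivariant cohomology class is K\"ahler on its one-skeleton. A weaker condition on the one-skeleton already gives the strong equivariant holomorphic Morse inequalities. In dimension three we prove an algebraicity theorem with no positivity assumption: a compact complex threefold without odd cohomology is Moishezon and rational as soon as a two-dimensional torus acts on it effectively. Hence no complex structure on $S^6$, and no exotic one on $\CP^3$, has such a torus of automorphisms. We also show that Tolman's manifold has no invariant complex structure, which answers a question of Wu.}
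\end{quote}

\section{Introduction}

The Atiyah--Bott formula holds for a holomorphic torus action on any compact complex manifold. Finer statements, which relate the fixed points to single cohomology groups, depend on how the orbits of the complexified torus behave. On a K\"ahler manifold this behavior is controlled by the moment map, and one obtains the equivariant holomorphic Morse inequalities of Witten \cite{Wi}, Mathai--Wu \cite{MW}, Wu \cite{Wu} and Wu--Zhang \cite{WZ}. In \cite{Wu}, Wu showed that they can fail without a K\"ahler metric. He also used them to reprove that Tolman's Hamiltonian manifold \cite{T} has no invariant K\"ahler structure. He then asked whether that manifold has an invariant complex structure at all, and whether the inequalities hold for an invariant complex structure on a Hamiltonian manifold that is not compatible with the symplectic form \cite[Remark 4.6]{Wu}. Later he replaced the K\"ahler condition by the assumption that all orbits have limits and that these limits order the fixed components \cite{Wu2}. The difficulty is to verify such an assumption for an unknown complex structure, whose orbits might be recurrent.

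Let a compact torus $T$ act holomorphically on a compact connected complex manifold $M$. The \emph{one-skeleton} is the union of the $T$-orbits of dimension at most one. If the fixed points are isolated and the weights at each of them are pairwise independent, as in \cite{GKM}, the part of the one-skeleton through the fixed points is a finite union of spheres. This can happen for $\dim T=2$ and $M$ of any dimension. Chang and Skjelbred \cite{ChS} showed that the one-skeleton determines the equivariant cohomology of an equivariantly formal space. The purpose of this paper is to show that it also decides whether $M$ is K\"ahler.

In section 2 we prove that if the orbits in the one-skeleton have limits and form no cycle, then the same is true of all orbits. In that case $M$ is bimeromorphic to a weighted projective bundle over a fixed component, and the strong inequalities hold. Section 3 contains the K\"ahler criterion (Theorem~\ref{KAHLER}). It answers Wu's second question affirmatively when the weights are pairwise independent and the complex structure has the same weights as the symplectic form. In section 4 we show that every compact complex threefold with an effective holomorphic $T^2$-action and no odd cohomology is Moishezon (Theorem~\ref{THREE}). In section 5 we answer Wu's first question, and we give an example which shows that the hypotheses are needed.

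The closest earlier result is the theorem of Ishida and Karshon \cite{IK} that $M$ is a toric variety if it has a fixed point and $\dim T=\dim_\CC M$. Our Lemma~\ref{ORBIT} is a version for single orbits of their completeness argument, and a non-K\"ahler version of Atiyah's theorem on orbit closures \cite{A}, on which \cite{T} is based. Filtrations for actions already known to be meromorphic were studied by Carrell and Sommese \cite{CS}. Further work on Tolman-type manifolds is in \cite{GKZ,LP}. Automorphism groups of complex structures on $S^6$ were studied by Huckleberry, Kebekus and Peternell \cite{HKP}, whose theorem concerns groups with an open orbit and so does not reach two-dimensional tori.

Throughout, cohomology has real coefficients, $\TC$ is the complexification of $T$, and $\gt=\sqrt{-1}\,\mathrm{Lie}(T)$. For $\xi\in\gt$, the element $e^\xi\in\TC$ acts on a vector of weight $\lambda$ by $e^{\langle\lambda,\xi\rangle}$. We put $d^ch=-dh\circ J$. A compact complex manifold is of \emph{class $\mathcal C$} if it is bimeromorphic to a K\"ahler manifold.

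\section{Orbits of the complex torus and the one-skeleton}

In this section and the next, $M$ is a compact connected complex manifold of dimension $n$. The torus $T\ne\{1\}$ acts effectively and holomorphically, and $M^T\ne\emptyset$. The action extends to $\TC$. We denote the components of $M^T$ by $F_a$. The hyperplanes $\lambda^\perp$, for the non-zero isotropy weights $\lambda$, divide $\gt$ into open cones, the \emph{action chambers}.

For $p\in M^T$, choose coordinates on $T_pM$ which diagonalize $T$. There is a $T$-equivariant biholomorphism $\varphi_p$ from a polydisc $B_p\subset T_pM$ onto a neighborhood of $p$. For $v\in B_p$, the set of $\xi\in\gt$ with $e^\xi v\in B_p$ is convex. Hence $\varphi_p(gv)=g\varphi_p(v)$ whenever $g\in\TC$ and $v,gv\in B_p$. So $\varphi_p$ extends to a $\TC$-equivariant local biholomorphism
\begin{equation}\label{chart}
\varphi_p\colon V_p=\TC\cdot B_p\longrightarrow M,
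\end{equation}
which need not be injective. For a chamber $C$, let $T_p^C\subset V_p$ be the sum of the weight spaces whose weights are negative on $C$. The map $\varphi_p$ is injective on $T_p^C$, because any two of its vectors are moved into $B_p$ by a common element of $\TC$.

We say that $x\in M$ \emph{converges in $C$} if, for $\xi\in C$, the point $e^{t\xi}x$ tends to some $p\in M^T$ as $t\to+\infty$. We then write $p=\pi_C(x)$. This is equivalent to $x\in\varphi_p(T_p^C)$, so it depends only on $C$ and on the orbit $\TC x$.

\begin{defn}
An \emph{edge} is an orbit $\TC y$ such that $\dim Ty=1$ and $y$ converges in some chamber $C$. It is \emph{complete} if $y$ also converges in $-C$. Its closure is then a rational curve, which any chamber $C$ orients from $\pi_{-C}(y)$ to $\pi_C(y)$.

Given $C$, let $\prec$ be the transitive relation generated by putting $a\prec b$ when a complete edge runs from $F_a$ to $F_b$. The chamber $C$ is \emph{acyclic} if $a\prec a$ never holds.
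\end{defn}

\begin{thm}\label{MERO}
Suppose that all edges are complete and that some chamber $C$ is acyclic. Then\\
1. every point converges in every chamber, and every orbit map $\TC\to M$ extends holomorphically to a compact toric variety;\\
2. if $x\notin M^T$, $\pi_{-C}(x)\in F_a$ and $\pi_C(x)\in F_b$, then $a\prec b$;\\
3. $M$ is bimeromorphic to a bundle of weighted projective spaces over one of the $F_a$. It is of class $\mathcal C$ if the $F_a$ are K\"ahler, and it is Moishezon and rational if $M^T$ is finite.
\end{thm}

\begin{rmk}\label{WHEN}
An edge lies in a component $N$ of $M^K$ which meets $M^T$, where $K$ is a subtorus of codimension one. If $N$ is K\"ahler, the action on $N$ is Hamiltonian \cite{Fr}, and the flow $e^{t\xi}$ is the gradient flow of a Morse--Bott function. The edge is then complete. This applies if $N$ is a curve, or a surface with even $b_1$ \cite[Theorem IV.3.1]{BHPV}. In particular, when the fixed points are isolated and have pairwise independent weights, the hypothesis of Theorem~\ref{MERO} is a condition on a finite graph.
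\end{rmk}

The first step moves convergence from one chamber to the next.

\begin{lemma}\label{ORBIT}
Suppose that all edges are complete, and let $x$ converge in one chamber. Then $x$ converges in all chambers, and its orbit map extends holomorphically to the toric variety of the fan of chambers. If $x\notin M^T$, then for every $C$ a non-empty chain of edges, oriented by $C$, leads from $\pi_{-C}(x)$ to $\pi_C(x)$.
\end{lemma}

\begin{proof}
Let $C_1$ and $C_2$ be chambers with a common facet, spanning the hyperplane $H$. Let $\eta$ lie in the relative interior of the facet. Suppose that $x=\varphi_p(v)$ with $v\in T_p^{C_1}$. Write $v=v_0+v_1$, where the weights of $v_0$ vanish on $H$ and those of $v_1$ are negative on $\eta$. If $v_0=0$, then $v\in T_p^{C_2}$ and $x$ converges to $p$ in $C_2$.

If $v_0\ne0$, the point
\[
y=\varphi_p(v_0)=\lim_{t\to+\infty}e^{t\eta}x
\]
lies on an edge. Since the edge is complete, $y=\varphi_q(v_0')$ for some $q\in M^T$ and $v_0'\in T_q^{C_2}$. After moving $x$ in its orbit, we may assume that $v_0'\in B_q$. Then $e^{t\eta}x$ lies in $\varphi_q(B_q)$ for all $t\ge t_0$. The flow is linear in this chart, and the trajectory converges to $v'_0$. Therefore $e^{t_0\eta}x=\varphi_q(v_0'+v_1')$, where the weights of $v_1'$ are negative on $\eta$, hence on $C_2$. So $x$ converges to $q$ in $C_2$.

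Any two chambers are joined by a sequence of such steps. We can go from $-C$ to $C$ crossing each hyperplane exactly once. At each step $C_2$ and $C$ lie on the same side of $H$, so $C$ orients the edge from $p$ to $q$. If $v_0=0$ at every step, then $v=0$ and $x$ is fixed.

Finally, for $v\in T_p^C$ the map $g\mapsto gv$ extends to a map from the affine toric variety of $C$ into $T_p^C$. The compositions of these maps with the $\varphi_p$ agree on $\TC$, so they glue.
\end{proof}

For the rest of the section we assume the hypotheses of Theorem~\ref{MERO}. Fix an integral vector $\xi\in C$ and a Hermitian metric on $M$. Let $\phi_t=e^{t\xi}$, and let $V$ be the vector field of this flow.

Call neighborhoods $U_a$ of the $F_a$ \emph{small} if their closures are disjoint and each segment of a trajectory in $\overline U_a$ lies in one of finitely many fixed charts $\varphi_p(\frac12B_p)$ with $p\in F_a$. Sufficiently thin neighborhoods are small, since the flow does not change the coordinates of weight zero. By linearity, a half-trajectory in $\overline U_a$ converges to a point of $F_a$, and the segments in $\overline U_a$ have uniformly bounded length. The next lemma is the no-cycle argument of smooth dynamics.

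\begin{lemma}\label{TIME}
Given neighborhoods $U_a$ of the $F_a$, there are open neighborhoods $U_a'$ and a constant $\tau$ with the following property. A forward trajectory starting in $U_a'$ converges to a point of some $F_b$ with $b\succeq a$, and it spends time at most $\tau$ outside $\bigcup_{b\succeq a}U_b$.
\end{lemma}

\begin{proof}
We may assume that the $U_a$ are open and small. We use descending induction on $a$. Let $S_a$ be the compact set of points of $\partial U_a$ whose backward trajectory stays in $\overline U_a$. Such a point converges in $-C$ to a point of $F_a$. By Lemma~\ref{ORBIT}, it converges in $C$ to a point of some $F_b$ with $b\succ a$. By compactness, all points of some neighborhood $O$ of $S_a$ enter $\bigcup_{b\succ a}U_b'$ within a bounded time.

As a starting point tends to $F_a$, the time at which it first leaves $U_a$ tends to infinity. So the exit points accumulate only on $S_a$. Choose $U_a'\subset U_a$ so that every trajectory from $U_a'$ either stays in $U_a$ or first leaves it at a point of $O$. The assertion follows in both cases.
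\end{proof}

\begin{proof}[Proof of Theorem~\ref{MERO}]
Let $G$ be the set of points which converge in one, hence in every, chamber. Choose small neighborhoods $U_a\Subset\widetilde U_a$, with unions $U$ and $\widetilde U$. By Lemma~\ref{TIME}, $G=\bigcup_{a,t}\phi_t(U_a')$, so $G$ is open and non-empty.

A point of $G$ also converges backward. Hence its whole trajectory spends time at most $\tau$ outside $U$. By Fatou's lemma, the trajectory of any $x\in\overline G$ spends time at most $\tau$ outside $\overline U$. A passage between $\overline U$ and $M\setminus\widetilde U$ takes a definite amount of time, so the number of passages is bounded independently of $x$. Thus the trajectory eventually stays in one $\widetilde U_a$, and $x\in G$. Since $M$ is connected, $G=M$. Parts 1 and 2 now follow from Lemma~\ref{ORBIT}.

The same count bounds the lengths of all trajectories. For $x\in M$, let $\Gamma_x\subset\CP^1\times M$ be the graph of the holomorphic extension of $s\mapsto s^\xi x$. We may take the metric to be $T$-invariant. The area of $\Gamma_x$ is then a constant plus $2\pi\int|V(\phi_tx)|^2\,dt$, so it is bounded independently of $x$.

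Let $u\in\CC^*$ act on $\CP^1\times M$ by $(s,y)\mapsto(us,u^\xi y)$. In the Barlet space of compact one-cycles \cite{BM}, the invariant cycles of degree one over $\CP^1$ form a closed analytic set. Each of them is some $\Gamma_x$ plus components over $0$ and $\infty$. The irreducible ones are the $\Gamma_x$, and they form a Zariski open subset. Its closure $\mathcal Z$ is analytic and consists of cycles of bounded area, so it is compact. By Remmert's theorem,
\[
\{(s,x,y)\mid (1,x)\text{ and }(s,y)\text{ lie on one cycle of }\mathcal Z\}
\]
is analytic in $\CP^1\times M\times M$. Over $\CC^*$ it is the graph of the action. So $(s,x)\mapsto s^\xi x$ is meromorphic on $\CP^1\times M$.

Let $W_a=\{x\mid\pi_{-C}(x)\in F_a\}$. The charts (\ref{chart}) make $W_a$ an injectively immersed submanifold. They also make $\pi_{-C}\colon W_a\to F_a$ a locally trivial bundle, whose fiber is a vector space on which $\xi$ has positive weights. Put
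\begin{equation}\label{Pa}
P_a=\big((W_a\times\CC)\setminus(F_a\times0)\big)/\CC^*,\qquad u\cdot(x,s)=(u^\xi x,us).
\end{equation}
This compact orbifold is a bundle of weighted projective spaces over $F_a$, and it contains $W_a$ as the set $s\ne0$. The coordinate $s$ is a section of an orbifold line bundle which is ample on the fibers. So $P_a$ is K\"ahler if $F_a$ is.

Since the $W_a$ cover $M$, one of them is open. For this $a$, the invariant meromorphic map $(x,s)\mapsto s^{-\xi}x$ descends to $P_a$ and restricts to the inclusion of $W_a$ in $M$. It is therefore bimeromorphic.
\end{proof}

\begin{cor}\label{MORSE}
Assume the hypotheses of Theorem~\ref{MERO}, and let $M^T$ be finite. Let $E$ be an equivariant holomorphic vector bundle, and let $n^{p,C}=\dim T_p^C$. Then
\[
\sum_{p\in M^T}t^{n^{p,C}}\mathrm{char}(E_p)\prod_{\langle\lambda,C\rangle>0}\frac1{1-e^{-\lambda}}\prod_{\langle\lambda,C\rangle<0}\frac{e^{\lambda}}{1-e^{\lambda}}
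=\sum_kt^k\,\mathrm{char}\,H^k(M,\mathcal O(E))+(1+t)Q^C(t).
\]
Here $\lambda$ runs over the weights at $p$, the fractions stand for geometric series, and $Q^C(t)$ has non-negative coefficients.
\end{cor}

\begin{proof}
Wu \cite{Wu2} proves these inequalities on a compact complex manifold under two assumptions: all orbits of all subgroups $\CC^*\subset\TC$ have limits, and the orbits oriented by $C$ generate a partial order on the fixed components. These are parts 1 and 2 of Theorem~\ref{MERO}.
\end{proof}

\section{A criterion for the K\"ahler condition}

A class $\alpha\in H^2_T(M)$ restricts on $F_a$ to an ordinary class plus a constant $\mu_a\in\gt^*$. Let a complete edge run from $F_a$ to $F_b$ with respect to $C$, and let $\xi\in C$. With a suitable sign convention, the integral of $\alpha$ over the closure of the edge is a positive multiple of $\langle\mu_b-\mu_a,\xi\rangle$. We call $\alpha$ K\"ahler on a submanifold if its underlying ordinary class restricts to a K\"ahler class there. For a point this is no condition.

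\begin{thm}\label{KAHLER}
Let $T$ act effectively and holomorphically on a compact connected complex manifold $M$, with $M^T\neq\emptyset$. The following are equivalent.\\
1. $M$ is K\"ahler.\\
2. Some $\alpha\in H^2_T(M)$ is K\"ahler on every component of $M^K$ that meets $M^T$, for every subtorus $K$ of codimension one.\\
3. All edges are complete, and some $\alpha\in H^2_T(M)$ is K\"ahler on each $F_a$ and has positive integral over each edge.\\
If $\alpha$ is as in 2 or 3, then the $(1,1)$-part of its underlying class is a K\"ahler class on $M$.
\end{thm}

Part 1 implies part 2 by averaging and Frankel's theorem \cite{Fr}, and part 2 implies part 3 by Remark~\ref{WHEN}. Assume part 3 from now on. Every chamber $C$ is acyclic, since $\langle\mu_a,\xi\rangle$ increases along the edges. So Theorem~\ref{MERO} applies, and we keep the notation of its proof. The manifold $M$ is of class $\mathcal C$, and hence it has a Hodge decomposition \cite{DGMS}. Let $\theta$ be an invariant closed real $(1,1)$-form representing the $(1,1)$-part of $\alpha$. It has the same class as $\alpha$ on each $F_a$ and on each edge. After adding $dd^c$ of an invariant function, we may assume that each $\theta|_{F_a}$ is a K\"ahler form.

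We recall some terminology \cite{Bo}. A $(1,1)$-class on a compact K\"ahler $d$-fold is \emph{pseudo-effective} if it contains a closed positive current $S$. Its \emph{volume} is the supremum of $\int S_{\rm ac}^d$ over such currents, where $S_{\rm ac}$ is the absolutely continuous part. The volume is positive exactly when the class is \emph{big}, that is, contains a K\"ahler current. For a nef class the volume is the top self-intersection number.

\begin{lemma}\label{BIG}
Let $\nu\colon Z\to M$ be a holomorphic map from a compact connected K\"ahler manifold. Then $\nu^*[\theta]$ is pseudo-effective. It is big if $\nu$ is generically finite onto its image.
\end{lemma}

\begin{proof}
The field $JV$ generates a circle in $T$. So the one-form $\theta(\cdot,JV)$ is closed, and it vanishes on $M^T$. The open set among the $W_a$ retracts onto $F_a$ and contains the complement of a proper analytic subset of $M$. Hence $H^1(M)\to H^1(M^T)$ is injective, and $\theta(\cdot,JV)=dh$ for some function $h$. Since $\theta$ has type $(1,1)$, we have $L_V\theta=dd^ch$. The function $h$ has a constant value $h_a$ on $F_a$. Its increment along an edge is a positive multiple of the integral of $\theta$. Thus $a\prec b$ implies $h_a<h_b$.

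Fix $a$, and write $\pi=\pi_{-C}$. On $W_a$ the maps $\phi_{-t}$ converge exponentially to $\pi$, together with all derivatives, on compact sets. Therefore
\[
\psi=-\int_0^\infty(h\circ\phi_{-t}-h_a)\,dt
\]
is smooth on $W_a$. It satisfies
\[
\theta+dd^c\psi=\pi^*(\theta|_{F_a}),\qquad V\psi=h_a-h.
\]
Give the line bundle on the orbifold (\ref{Pa}) a Hermitian metric whose curvature is positive along the fibers, and put $\rho=-\log|s|^2$ on $W_a$. The flow lifts to this bundle and preserves $s$. Since $P_a$ is compact, $V\rho$ is bounded. For small $\eps>0$, the function $u_a=\psi+\eps\rho$ satisfies
\begin{equation}\label{pos}
\theta+dd^cu_a>0\quad\text{on }W_a.
\end{equation}

Let $\Sigma$ be the boundary of a compact neighborhood of $F_a$ in $W_a$. Choose $\delta>0$ and neighborhoods $U_b$ on which $h\ge h_a+2\delta$, for $b\succ a$. By Lemma~\ref{TIME} and the compactness of $\Sigma$, the forward trajectories from $\Sigma$ spend a bounded time outside $\bigcup_{b\succ a}U_b$. For small $\eps$ we have $Vu_a\le-\delta$ in this union. Hence
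\[
u_a(\phi_ty)\le\text{const}-\delta t\qquad(y\in\Sigma,\ t\ge0).
\]
So $u_a\to-\infty$ along every sequence which leaves all compact subsets of $W_a$. Such a sequence cannot converge in $M$ to a point of $W_a$, for otherwise trajectories from $\Sigma$ would spend arbitrarily long times near $F_a$. Thus $W_a$ is an embedded submanifold, and $u_a$ tends to $-\infty$ at $\overline W_a\setminus W_a$.

Now take $a$ minimal among the indices with $\nu(Z)\cap W_a\ne\emptyset$. By Lemma~\ref{TIME} for $-C$, the set $\bigcup_{b\preceq a}W_b$ is open. So $\nu^{-1}(W_a)$ is open in $Z$. Extend $u_a\circ\nu$ by $-\infty$ to a function $u$ on $Z$. It is upper semicontinuous, and the sub-mean inequality is trivial where it equals $-\infty$. By (\ref{pos}), $\nu^*\theta+dd^cu$ is therefore a closed positive current. If $\nu$ is generically finite, this current is smooth and strictly positive on a non-empty open set, so the volume is positive.
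\end{proof}

\begin{proof}[Proof of Theorem~\ref{KAHLER}]
We use three known results.
\begin{itemize}
\item[(a)] On a compact K\"ahler manifold, a nef class which is not K\"ahler has zero top self-intersection on some irreducible subvariety of positive dimension \cite{DP}.
\item[(b)] A $(1,1)$-class on a compact complex manifold is nef if its pull-back by a surjective holomorphic map from a compact complex manifold is nef \cite{P}.
\item[(c)] On a compact complex manifold, a nef and big class with positive top self-intersection on every irreducible subvariety of positive dimension is K\"ahler \cite[Theorem 1.1]{CT}.
\end{itemize}
Let $\widetilde M\to M$ be a modification with a K\"ahler class $\kappa$, and let $\beta$ be the pull-back of $[\theta]$. Suppose that $\beta$ is not nef. Then $\beta+t\kappa$ is nef but not K\"ahler for some $t>0$. Let $Z$ be a K\"ahler resolution of a subvariety given by (a). On $Z$ the class $\kappa$ is big, and $\beta$ is pseudo-effective by Lemma~\ref{BIG}. So $\beta+t\kappa$ is nef and big on $Z$, and its top self-intersection is positive. This is a contradiction.

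Hence $\beta$ is nef, and $[\theta]$ is nef by (b). Applying Lemma~\ref{BIG} to K\"ahler resolutions of the subvarieties of $M$ shows that $[\theta]$ has positive top self-intersection on each of them. The lemma also gives a K\"ahler current in $\beta$, whose direct image is a K\"ahler current in $[\theta]$. Now apply (c).
\end{proof}

\begin{cor}\label{SYMP}
Let $(M,\omega)$ be a compact connected Hamiltonian $T$-manifold with isolated fixed points, and let $J$ be an invariant complex structure. Assume one of the following.\\
1. $\omega(v,Jv)>0$ for each non-zero $v$ tangent to a one-dimensional $T$-orbit.\\
2. At each fixed point the weights of $\omega$ are pairwise independent, and $J$ has the same weights.\\
Then $(M,J)$ is a projective rational manifold, $[\omega]$ is a K\"ahler class on it, and the strong inequalities hold for all chambers.
\end{cor}

\begin{proof}
In case 1, on each $M^K$ of the one-skeleton the moment map is strictly monotone along the non-constant trajectories. So the edges are complete and have positive area. In case 2, the closures of the edges are symplectic spheres. Their complex and symplectic orientations agree, because the weights do. Apply Theorems~\ref{MERO} and~\ref{KAHLER} to the equivariant symplectic class. Since $M$ is rational, $H^{2,0}(M)=0$.
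\end{proof}

\begin{ex}
Let $M$ be a coadjoint orbit of a compact group. Let $T$ be a subtorus of the maximal torus whose weights at each fixed point are pairwise independent. A generic two-dimensional subtorus will do. Let $J$ be any $T$-invariant complex structure with the standard weights. Its equivariant first Chern class has the standard values at the fixed points, so it is the standard class. By Theorem~\ref{KAHLER}, $(M,J)$ is a Fano manifold. For $M=\CP^n$ it has index $n+1$, so it is biholomorphic to $\CP^n$ \cite{KO}.
\end{ex}

\section{Applications to threefolds}

In dimension three we can dispense with all assumptions on the signs of the weights.

\begin{thm}\label{THREE}
Let $M$ be a compact connected complex threefold with $H^{\rm odd}(M)=0$. If a two-dimensional torus acts effectively and holomorphically on $M$, then $M$ is Moishezon and rational.
\end{thm}

\begin{cor}
1. The automorphism group of a complex structure on a rational homology six-sphere contains no two-dimensional compact torus.\\
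2. A complex manifold homeomorphic to $\CP^3$ whose automorphism group contains such a torus is biholomorphic to $\CP^3$.
\end{cor}

\begin{proof}
A Moishezon threefold has $b_2>0$. A Moishezon threefold homeomorphic to $\CP^3$ is isomorphic to $\CP^3$ \cite[\S5.3]{Ko}.
\end{proof}

Call a fixed point \emph{extremal} if its non-zero weights lie in an open half-space of $\gt^*$. The theorem will follow from two propositions.

\begin{prop}\label{SOURCE}
In the setting of section 2, suppose that $\dim T=n-1$, that all edges are complete, and that there is an extremal fixed point. Then $M$ is bimeromorphic to $\CP^{n-1}\times B$ for a compact curve $B$.
\end{prop}

\begin{proof}
All points near the extremal fixed point converge in some chamber. By Lemma~\ref{ORBIT}, uncountably many free orbits have closures which are compact hypersurfaces and are images of toric varieties. The orbits define a singular holomorphic foliation of codimension one. By the theorem of Jouanolou and Ghys \cite{Gh}, such a foliation on a compact complex manifold has a non-constant meromorphic first integral if it has infinitely many compact invariant hypersurfaces. Resolve the first integral equivariantly and take the Stein factorization. We get an equivariant modification $\widetilde M$ and an invariant map $f\colon\widetilde M\to B$ onto a curve, with connected fibers.

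Uncountably many smooth fibers $\widetilde M_b$ are strict transforms of the hypersurfaces above. In such a fiber, a generic one-parameter subgroup has a limit, which is a fixed point. So the fiber is a toric variety \cite{IK}, and its anticanonical bundle is big. By semicontinuity, we can choose such a $b$ at which $h^0(\widetilde M_b,-mK_{\widetilde M})$ takes its generic value for every $m$. For large $m$, the differences of the weights in this space generate the weight lattice. By Grauert's theorem, the weight vectors extend to $\widetilde M$ after a twist by an ample bundle on $B$. Averaging over $T$ makes the extensions weight vectors.

Taking products and quotients, we find a non-zero meromorphic function of each weight. Those for a basis of the lattice, together with $f$, give an equivariant meromorphic map to $(\CP^1)^{n-1}\times B$. It has degree one on the general toric fiber, so it is bimeromorphic.
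\end{proof}

Now let $M$ and $T$ be as in Theorem~\ref{THREE}. The action is equivariantly formal. By the localization theorem, each component of each $M^K$ has no odd cohomology and contains a fixed point. If $K$ is a circle, such a component has dimension at most two and is therefore K\"ahler. So all edges are complete by Remark~\ref{WHEN}. Moreover, $H_T^*(M)\to H_T^*(M^T)$ is injective, and the one-skeleton is connected \cite{ChS}.

\begin{prop}\label{EXT}
Under the hypotheses of Theorem~\ref{THREE}, there is an extremal fixed point.
\end{prop}

\begin{proof}
Suppose that there is none. A fixed curve would have two independent non-zero weights, so $M^T$ is finite. If two weights at a fixed point were parallel, a circle would fix a K\"ahler surface. At an extremum of the moment map of that surface, two weights would lie on one ray and the third would be independent of them. That point would be extremal. So at each fixed point $p$ the weights $\lambda_1,\lambda_2,\lambda_3$ are pairwise independent, and $\sum a_i\lambda_i=0$ for positive integers $a_i$ without common factor. The one-skeleton is a connected union of spheres. We shall show that $M$ is fibered by complex tori, and then construct a non-zero equivariant class which vanishes on $M^T$.

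\emph{1. Transition maps.} Let $z_1,z_2,z_3$ be the coordinates at $p$, and put $w_p=\prod z_i^{a_i}$. Then $V_p$ has the form $\{|w_p|<\eps\}$. Since the action is effective, $\TC$ is the kernel of $w_p$ in $(\CC^*)^3$. Choose integers $m_i$ with $\sum a_im_i=1$, and put $\sigma_p(s)=(s^{m_1},s^{m_2},s^{m_3})$. The map $(g,s)\mapsto g\sigma_p(s)$ identifies $\TC\times\{0<|s|<\eps\}$ with $V_p\setminus\{w_p=0\}$. We shrink $\eps$ whenever necessary.

Let the sphere tangent to the $z_1$-axis join $p$ to $q$, where it is tangent to the $z_1'$-axis. Near a $T$-orbit in this edge, $\varphi_q^{-1}\circ\varphi_p$ is well defined. By the convexity argument used for (\ref{chart}), it extends to a $\TC$-equivariant map $\vartheta$ from $\{z_1\ne0,\,|w_p|<\eps\}$ to $\{z_1'\ne0\}\subset V_q$, with $\varphi_q\circ\vartheta=\varphi_p$. Its inverse extends in the same way. By Laurent expansion, a holomorphic weight vector on the domain of $\vartheta$ is a monomial times a holomorphic function of $w_p$. Therefore
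\begin{equation}\label{trans}
\vartheta(g,s)=(u(s)g,\gamma(s)),
\end{equation}
where $\gamma$ is a germ of biholomorphism of $(\CC,0)$. The map $u$ has the form $u(s)=s^\delta u^0(s)$, with $\delta\in\gt$ integral and $u^0$ a holomorphic germ with values in $\TC$. We call $\delta$ the \emph{order} of the map (\ref{trans}). Orders add under composition.

\emph{2. A flat torus.} Consider the triangle
\[
\Delta_p=\{\eta\in\gt\mid\langle\lambda_i,\eta\rangle+m_i\ge0,\ i=1,2,3\}.
\]
Its side $\langle\lambda_1,\eta\rangle+m_1=0$ consists of those $\eta$ for which $e^{\eta\log s}\sigma_p(s)$ has a limit in $\{z_1\ne0\}$ as $s\to0^+$. By (\ref{trans}), translation by $\delta$ carries this side onto the corresponding side of $\Delta_q$. The two triangles then lie on opposite sides of it, because the weight of the $z_1'$-axis is $-\lambda_1$. Gluing along all sides gives a closed connected translation surface $S$, possibly with cone points at the vertices.

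The corner of $\Delta_p$ between the first two sides determines the orbit $O=\varphi_p(\{z_3=0,\,z_1z_2\ne0\})$. All corners at one vertex of $S$ determine the same orbit. Let $\eta$ be a generic vector in the tangent cone $\{\lambda_1,\lambda_2\ge0\}$ of the corner. Then $p=\lim e^{-t\eta}x$ for $x\in O$, and $\{z_3=0\}$ is the sum of the weight spaces positive on $\eta$. So $O$ and $\eta$ determine the corner. The cones at one vertex therefore do not overlap, and the total angle is $2\pi$. It follows that $S=\gt/\Lambda$ for a lattice $\Lambda$.

The composite of the transition maps around a vertex is a map from $\{z_1z_2\ne0\}$ to itself, defined for small $|w_p|$, which preserves $\varphi_p$. It fixes the orbit $\{z_3=0\}$ pointwise, since $\varphi_p$ is injective there. As $\varphi_p$ is a local biholomorphism, the composite is the identity. Hence composition along loops represents the abelian group $\pi_1(S)=\Lambda$ by maps of the form (\ref{trans}) which preserve $\varphi_p$. Their orders span $\gt$.

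\emph{3. Compact orbits.} Choose two such maps $(u_1,\gamma_1)$ and $(u_2,\gamma_2)$ with independent orders $\delta_1$ and $\delta_2$. They commute, so
\begin{equation}\label{comm}
\frac{u_1(\gamma_2(s))}{u_1(s)}=\frac{u_2(\gamma_1(s))}{u_2(s)}.
\end{equation}
At $s=0$ this reads $\gamma_2'(0)^{\delta_1}=\gamma_1'(0)^{\delta_2}$. So both derivatives are roots of unity. After passing to powers, we may assume that they equal $1$. If the $\gamma_i$ are not both the identity, then $\gamma_i(s)=s(1+c_is^m+\cdots)$ for some $m\ge1$ and $(c_1,c_2)\ne(0,0)$. The terms of order $m$ in (\ref{comm}) give $c_2\delta_1=c_1\delta_2$, which is impossible.

Thus $u_1(s)$ and $u_2(s)$ fix the point $\varphi_p(\sigma_p(s))$. We have $\log|u_i(s)|=\delta_i\log|s|+O(1)$. So for small $s\ne0$ they generate a cocompact lattice in $\TC$, and the orbit of this point is a compact complex two-torus.

\emph{4. A fibration.} These tori fill an open set. By \cite{Gh} there is a non-constant invariant meromorphic function. Resolve it and take the Stein factorization $\widetilde M\to B$. The indeterminacy locus is invariant and has dimension at most one, so it misses the tori. A general one of the tori is therefore a whole fiber, disjoint from the exceptional set. Hence each fiber of $\widetilde M\to M$ is mapped to a point of $B$. We obtain an invariant holomorphic map $f\colon M\to B$ with connected fibers. Since the one-skeleton is connected, $M^T$ lies in one fiber $f^{-1}(b_0)$.

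Let $D$ be a small disc around $b_0$. Put $M'=f^{-1}(D)$ and $M''=f^{-1}(B\setminus b_0)$. For a suitable punctured disc $D_s^*$ in the $s$-plane, $\varphi_p$ induces a finite equivariant covering
\[
P=(\TC\times D_s^*)/\langle u_1,u_2\rangle\longrightarrow M'\cap M''.
\]
The torus $T$ acts freely on $P$, and $P/T$ is a trivial bundle of real two-tori over $D_s^*$. So the classes in $H^2_T(P)=H^2(P/T)$ which vanish on a fiber form a space $R$ of dimension two. On a fiber, $P\to P/T$ is the quotient of a torus by a subtorus, which is a trivial bundle. Hence $H^2(BT)$ maps into $R$. The monodromy of $P\to D_s^*$ adds $\delta_i\in H_1(T)$ to the period belonging to $u_i$. So $H_1(T)\to H_1(P)$ is zero. The exact sequence
\[
H^1(P)\to H^1(T)\cong H^2(BT)\to H^2(P/T)
\]
now shows that
\begin{equation}\label{onto}
H^2(BT)\longrightarrow R\quad\text{is an isomorphism.}
\end{equation}

\emph{5. A class vanishing at the fixed points.} Integration over the fibers, counted with multiplicities, is a surjection of sheaves $R^4f_*\RR\to\RR$. Its kernel is supported on a finite set. The cohomology of a constructible sheaf on $D$ or on $B\setminus b_0$ vanishes above degree one. By the Leray spectral sequence, there are thus closed four-forms $\kappa'$ on $M'$ and $\kappa''$ on $M''$ whose integral over a general fiber is $1$. We may take them to be $T$-invariant.

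Let $X_1,X_2$ be the vector fields of a basis of $\mathrm{Lie}(T)$, and put
\[
c'=\iota_{X_1}\iota_{X_2}\kappa',\qquad c''=\iota_{X_1}\iota_{X_2}\kappa''.
\]
These two-forms are closed and basic. So they define equivariant classes with zero moment map. Their integrals over the quotient of a general fiber by $T$ are equal and non-zero. Hence $c'-c''$ pulls back to an element of $R$. Pull-back by a finite covering is injective. By (\ref{onto}), there is $\chi\in H^2(BT)$ with $[c']=[c'']+\chi$ on $M'\cap M''$.

The Mayer--Vietoris sequence gives a class in $H^2_T(M)$ which restricts to $[c']$ on $M'$. It is non-zero on a general fiber, and it vanishes on $M^T\subset M'$. This contradicts the injectivity of $H^*_T(M)\to H^*_T(M^T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THREE}]
By Propositions~\ref{EXT} and~\ref{SOURCE}, $M$ is bimeromorphic to $\CP^2\times B$. Since $b_1(M)=0$, the curve $B$ is rational.
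\end{proof}

\section{Tolman's manifold and necessity of the hypotheses}

Tolman's manifold is a compact six-dimensional Hamiltonian $T^2$-manifold with six fixed points $p_i$. It admits no invariant K\"ahler structure \cite{T}. In the numbering of \cite[\S4]{Wu}, the values of the moment map at the fixed points are
\[
\mu_1=(0,0),\ \ \mu_2=(1,1),\ \ \mu_3=(0,3),\ \ \mu_4=(1,3),\ \ \mu_5=(4,0),\ \ \mu_6=(2,1).
\]
Its one-skeleton consists of nine spheres, which join the pairs $12$, $13$, $15$, $24$, $26$, $34$, $36$, $45$ and $56$.

\begin{thm}
Tolman's manifold has no $T^2$-invariant complex structure.
\end{thm}

\begin{proof}
Let $J$ be one. The nine spheres are components of fixed-point sets of circles, so they are complex curves. The weight of $J$ at $p_i$ along the sphere $ij$ is $\epsilon_{ij}$ times the primitive vector in the direction of $\mu_j-\mu_i$, where $\epsilon_{ij}=\epsilon_{ji}=\pm1$. The sums of the weights at the two ends of a sphere differ by a multiple of the weight of that sphere. For the spheres $12$, $13$, $15$, $26$, $24$, $34$ this gives
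\begin{align*}
\epsilon_{15}-\epsilon_{13}&=\epsilon_{26}-\epsilon_{24},&
\epsilon_{15}+\epsilon_{12}&=\epsilon_{34}+\epsilon_{36},\\
\epsilon_{13}+\epsilon_{12}&=\epsilon_{45}+\epsilon_{56},&
\epsilon_{24}-\epsilon_{12}&=\epsilon_{36}-\epsilon_{56},\\
\epsilon_{26}-\epsilon_{12}&=\epsilon_{45}-\epsilon_{34},&
\epsilon_{13}+\epsilon_{36}&=\epsilon_{24}+\epsilon_{45}.
\end{align*}
The solutions of this linear system are
\[
\epsilon_{13}=\epsilon_{15}=\epsilon_{45}=a,\quad
\epsilon_{24}=\epsilon_{26}=\epsilon_{36}=b,\quad
\epsilon_{12}=\epsilon_{56}=c,\quad
\epsilon_{34}=a-b+c.
\]
Replacing $J$ by $-J$ if necessary, we take $a=1$. Then $(b,c)$ is $(1,1)$, $(1,-1)$ or $(-1,-1)$.

In the last case the weights at each fixed point have sum zero. So no fixed point is extremal, contrary to Proposition~\ref{EXT}.

In the first case put $\mu_i'=\mu_i$. In the second case obtain $\mu'_i$ from $\mu_i$ by the permutation $(12)(34)(56)$ of the indices. In both cases, $\mu'_j-\mu_i'$ is a positive multiple of the weight at $p_i$ along $ij$, for each of the nine spheres. By \cite{ChS,GKM}, the $\mu'_i$ are the restrictions of a class in $H^2_T(M)$. Up to an overall sign, this class is positive on all edges. By Theorem~\ref{KAHLER}, $(M,J)$ is K\"ahler. Averaging gives an invariant K\"ahler structure, which contradicts Tolman's theorem.
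\end{proof}

The following example shows that we cannot omit acyclicity from Theorem~\ref{MERO}, or the condition on cohomology from Theorem~\ref{THREE}. Its singular fibers are built as in Mumford's degenerations of abelian varieties \cite{Mu}, but without a polarization.

\begin{ex}
Let $\zeta=e^{2\pi\sqrt{-1}/3}$. Identify $\gt$ with $\CC$ so that the integral lattice is $\Lambda=\ZZ[\zeta]$. The function $\ell(z)=\sum_{j=0}^2\zeta^j\log|z-\zeta^j|$ is continuous on $B^\circ=\CP^1\setminus\{1,\zeta,\zeta^2\}$. Its image lies within a bounded distance of three rays. So there is $c\in\CC$ such that $c+\ell$ has no zero. For $\delta\in\Lambda$, put
\[
q_\delta(z)=e^{c\delta}\prod_{j=0}^2(z-\zeta^j)^{\zeta^j\delta}\in\TC,
\]
where $c\delta$ and $\zeta^j\delta$ are regarded as elements of $\gt$. This is holomorphic on $B^\circ$, and $\log|q_\delta|=(c+\ell)\delta$. Hence the quotient of $\TC\times B^\circ$ by the action $(g,z)\mapsto(q_\delta(z)g,z)$ is a family of compact complex tori.

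Near $z=\zeta^j$, put $s=z-\zeta^j$. Embed $\TC\times\CC^*$ in the smooth toric variety whose cones lie over the tiling of $\gt\times\{1\}$ by unit equilateral triangles with vertices in $\Lambda$. The action of $\Lambda$ extends to the part over a small disc. Its polydisc charts correspond to bounded neighborhoods of the triangles in the coordinate $\log|g|/\log|s|$. The element $\delta$ translates this coordinate by $(\zeta^j+o(1))\delta$. So the action is free and proper, and the quotient is proper over the disc.

We obtain a compact threefold $M$ with an effective $T^2$-action and six fixed points. At each of them the weights are pairwise independent and have sum zero. All edges are therefore complete, but the general orbit is compact and converges in no chamber. A holomorphic one-form is constant on the generating vector fields, and these have zeros. So it vanishes on the general fiber. On the other hand, the $\Lambda$-covering shows that $H^1(M)$ restricts non-trivially to that fiber. Hence $M$ is not of class $\mathcal C$. No fixed point has $n^{p,C}=0$, although $H^0(M,\mathcal O)\ne0$. Thus even the weak Morse inequalities fail here; compare \cite[Remarks 4.3 and 4.4]{Wu}.
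\end{ex}

\begin{rmk}
For a circle action the one-skeleton is all of $M$. Theorem~\ref{KAHLER} is still a numerical criterion in that case, but the existence of limits becomes a hypothesis. So we do not settle Wu's second question for arbitrary invariant complex structures on Hamiltonian circle manifolds. We also do not know whether Theorem~\ref{THREE} extends to actions of $T^{n-1}$ on $n$-folds with $n\ge4$. Steps 4 and 5 in the proof of Proposition~\ref{EXT} use $\dim T=2$.
\end{rmk}

\end{document}
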